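\documentclass[11pt,letterpaper]{amsart}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=1in,right=1in,top=1.3in,bottom=1.3in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathcal M}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bm}{\mathbf m}

\begin{document}

\title[Cohomology and formality for instanton moduli spaces]{Cohomology Rings and Formality for Unframed Instanton Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational cohomology ring of the moduli space $\M_k$ of unframed $\mathrm{SU}(2)$ instantons on $S^4$, for every charge $k$, in terms of an explicit finite complex. The ring is a square-zero extension of $\Q[\wp]/(\wp^{\lfloor k/2\rfloor+1})$, where $\wp$ is the point class of Donaldson theory, and $\M_k$ is formal. The proof rests on a vanishing theorem for self-dual complexes on the Uhlenbeck space. As applications, we find all Betti numbers for $k\le 11$, all Betti numbers below degree $8k/3+2$ for every $k$, and we show that the total Betti number is not polynomially bounded in $k$.
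\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\M_k$ be the moduli space of anti-self-dual $\mathrm{SU}(2)$-connections of charge $k\ge1$ on the round four-sphere, modulo all gauge transformations. It is a manifold of dimension $8k-3$ \cite{AHS}, and its points are described by the matrices of \cite{ADHM}. Its topology has remained much less explicit. The space $\M_1$ is an open ball, and $\M_2$ is homotopy equivalent to the Grassmannian of planes in $\mathbb R^5$ \cite{Hat}. For general $k$, Furuta \cite{Fur} found the Euler characteristic
\begin{equation}\label{eq:furuta}
\chi(\M_k)=\#\{\text{positive divisors of }k\}.
\end{equation}

More is known in low degree. Framing an instanton at a point gives a principal $\mathrm{SO}(3)$-bundle over $\M_k$. Let $\wp\in H^4(\M_k,\Q)$ be one quarter of its Pontryagin class. The space of all irreducible connections modulo gauge has rational cohomology $\Q[\wp]$ \cite[\S5.1]{DK}. The Atiyah--Jones conjecture \cite{AJ}, proved by Boyer--Hurtubise--Mann--Milgram \cite{BHMM} (see also \cite{Kir}), implies that the restriction
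\begin{equation}\label{eq:AJ}
\Q[\wp]\to H^*(\M_k,\Q)
\end{equation}
is an isomorphism up to degree about $k/2$. There are also complete answers for the two partial compactifications of the framed moduli space: the cohomology of the Gieseker space \cite{Bar,NY} and the intersection cohomology of the Uhlenbeck space \cite{BFG}. These do not determine the cohomology of the open locus of genuine instantons. To our knowledge, the cohomology of $\M_k$ has not been computed for general $k$.

\subsection{A model for the cohomology}\label{subsec:model}
Let $A=\bigwedge(\xi_1,\xi_2,\dots)\otimes\Q[x_0,x_1,\dots]$ be the differential graded algebra with $\xi_i$ in degree $1$, with $x_i$ in degree $0$, and with
\begin{equation}\label{eq:d}
d\xi_m=\sum_{\substack{i+j=m\\ 0<i<j}}(j-i)\,\xi_i\xi_j,\qquad
dx_m=\sum_{i=1}^m(m+i)\,\xi_ix_{m-i}.
\end{equation}
Up to sign, this is the cochain complex of the Lie algebra $\mathfrak l=z^2\Q[z]\,\partial_z$ with coefficients in the polynomial functions of a quadratic differential $\sum x_iz^{i}(dz/z)^2$.

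We give $\xi_i$ and $x_i$ \emph{charge} $i$, and we call the number of factors $x_i$ in a monomial its \emph{length}. The monomials of charge $k$ and length $n$ span a finite-dimensional subcomplex. We write $H^p_{k,n}$ for its cohomology. Our main theorem is the following.

\begin{theorem}\label{thm:main}
For every $k\ge1$ there is an isomorphism
$$H^i(\M_k,\Q)\cong\bigoplus_{4(k-n)-p-3=i}(H^p_{k,n})^*.$$
It carries multiplication by $\wp$ to the transpose of $x_0:H^p_{k,n-1}\to H^p_{k,n}$.
\end{theorem}

\subsection{The point class, products and formality}
The cohomology of $\M_k$ carries a mixed Hodge structure, and the summands in Theorem \ref{thm:main} are its weight graded pieces. The weights leave very little room for products. Together with a positivity property of the Chern classes of the Dirac index bundle, this gives the full multiplicative structure.

\begin{theorem}\label{thm:ring}
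The isomorphism of Theorem \ref{thm:main} can be chosen so that
$$H^*(\M_k,\Q)=\Q[\wp]/(\wp^{\lfloor k/2\rfloor+1})\oplus J_k,\qquad J_k=\bigoplus_{p\ge2,\ n\ge0}(H^p_{k,n})^*,$$
where $J_k$ is an ideal with $J_k^2=0$. In particular, $\wp^j\ne0$ if and only if $2j\le k$. Moreover, $\M_k$ is formal over $\Q$.
\end{theorem}

Thus the complex \eqref{eq:d} determines the Sullivan model of $\M_k$.

\subsection{Applications to Betti numbers}
Theorem \ref{thm:main} expresses each Betti number $b_i(\M_k)$ through ranks of explicit integer matrices. We do not have a closed formula for all of these ranks, but many can be evaluated.

\begin{theorem}\label{thm:betti}
Let $k\ge1$.
\begin{enumerate}
\item For $0\le i<8k/3+2$, we have
$$b_i(\M_k)=\begin{cases}1& i=4j,\ 2j\le k,\\ \max(0,\,j-\lfloor k/2\rfloor-1)& i=4j-1,\\ 0&\text{otherwise.}\end{cases}$$
For $i>4k-4$, we have $b_i(\M_k)=0$.
\item For $k\le11$, the Poincar\'e polynomial is $\sum_{0\le j\le k/2}t^{4j}+\rho_k(t)$, where $\rho_k=0$ for $k=1,2,3,4,6$, and
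\begin{gather*}
\rho_5=t^{15},\qquad \rho_7=t^{19}+t^{23},\qquad \rho_8=t^{23},\qquad \rho_9=t^{23}+t^{27},\\
\rho_{10}=t^{27}+t^{31},\qquad \rho_{11}=t^{27}+2t^{31}+t^{35}.
\end{gather*}
\item The total Betti number of $\M_k$ is not bounded by any polynomial in $k$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:AJ}
The map \eqref{eq:AJ} is an isomorphism in degrees at most $4\lfloor k/2\rfloor+3$, and it is not injective in the next degree. It is surjective if and only if $k\in\{1,2,3,4,6\}$.
\end{corollary}

\subsection{On the intersection complex of the Uhlenbeck space}
The framed moduli space is the open leaf of a singular symplectic variety, the Uhlenbeck space. We resolve the direct image of its constant sheaf by a Chevalley--Eilenberg complex of intersection complexes (Theorem \ref{thm:resolution}). The stalks of these complexes vanish in a larger range than perversity requires, and self-duality turns this into a matching bound on their costalks. The two bounds let us check identities between morphisms on global cohomology. They also remove all obstructions to forming a total complex.

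A resolution of this kind was constructed for Drinfeld's compactification of $\mathrm{Bun}_B$ by Braverman--Gaitsgory \cite{BG}. The action of the Virasoro algebra on the equivariant cohomology of the compactified instanton spaces was predicted in \cite{AGT} and established in \cite{SV,MO,BFN}. As in the work of Lehn \cite{Leh}, we obtain it by commuting Heisenberg operators with a first Chern class.

\section{Preliminaries}

\subsection{Notation}
All sheaves and cohomology groups have rational coefficients, and all functors are derived. We write $\mathbb H^i$ for hypercohomology, $\mathscr H^i$ for cohomology sheaves, and $\mathbb D$ for Verdier duality. A partition $\lambda$ has size $|\lambda|$ and $\ell(\lambda)$ parts. The Lie algebra $\mathfrak l$ has the basis $e_m=z^{m+1}\partial_z$, $m\ge1$, with $[e_m,e_n]=(n-m)e_{m+n}$.

\subsection{Gieseker and Uhlenbeck spaces}
Let $\widetilde U_k$ be the moduli space of torsion-free sheaves on $\mathbb P^2$ of rank two with $c_2=k$, trivialized along the line at infinity. It is a smooth symplectic variety of dimension $4k$. The spaces $H^1(\mathbb P^2,E(-1))$ form a vector bundle $\mathscr V$ of rank $k$ on it.

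Let $\pi:\widetilde U_k\to U_k$ be the projective morphism to the Uhlenbeck space. It is an isomorphism over the locus $\jmath:U_k^\circ\hookrightarrow U_k$ of vector bundles. A point of $U_k$ is a formal sum
$$y=E+\sum_{i=1}^{\ell}\lambda_iz_i,\qquad E\in U_r^\circ,\quad z_i\in\C^2\text{ distinct},\quad r+|\lambda|=k.$$
The points with a given partition $\lambda$ form a smooth connected stratum $\Sigma_\lambda$ of dimension $4r+2\ell(\lambda)$. For a sequence $\bm=(m_1,\dots,m_q)$ of positive integers with $|\bm|\le k$, addition of points is a finite morphism
$$s_\bm:(\C^2)^q\times U_{k-|\bm|}\to U_k,\qquad (z_1,\dots,z_q,y)\mapsto y+\sum m_iz_i.$$
We let $I_k$ be the intersection complex of $U_k$, so that $\jmath^*I_k=\Q[4k]$.

The group $G=\SL\times\C^*$ acts on these spaces. The first factor changes the framing, and the second acts on $\C^2$ by $(t,t^{-1})$. Let $\pm a$ be the Chern roots of the standard representation of $\SL$, and put $\wp=a^2$. We set
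$$R=H^*(BG)=\Q[\hbar,\wp],\qquad \K=\Q(\hbar,a),$$
where $\hbar$ has degree $2$. We collect the standard facts that we need.

\begin{theorem}\label{thm:standard}
With the above notation, the following hold.
\begin{enumerate}
\item \cite{Don} For $k\ge1$, the group $\mathrm{SU}(2)/\pm1$ acts freely on $U_k^\circ$ with quotient $\M_k$. Hence $H^*(\M_k)=H^*_{\SL}(U_k^\circ)$, and the two meanings of $\wp$ agree.
\item \cite{Bar}, \cite[\S3]{NY} The morphism $\pi$ is semismall, and the cohomology of $\widetilde U_k$ is even and pure of Tate type. A $\C^*$-action which preserves the strata contracts $U_k$ to the point $o=k\cdot0$. This point is the only fixed point of the diagonal torus of $G$.
\item \cite[\S3]{Nak01} At $y=E+\sum\lambda_iz_i$ there is an isomorphism of analytic germs
$$(U_k,y)\cong(\C^{4r},0)\times\prod_i(U_{\lambda_i},o).$$
A point whose components have types $\mu^1,\dots,\mu^\ell$ corresponds to a point of type $\mu^1\cup\dots\cup\mu^\ell$.
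\item \cite{BFG} The stalk of $I_k$ at $o$ has cohomology $\mathbb H^*(U_k,I_k)$. This space has a basis indexed by the partitions $\lambda$ of $k$, with the element $\lambda$ in degree $-4\ell(\lambda)$.
\end{enumerate}
\end{theorem}

\subsection{Heisenberg operators}\label{subsec:heis}
Put $\Pi_k=\pi_*\Q[4k]$. By semismallness and the decomposition theorem,
\begin{equation}\label{eq:decomp}
\Pi_k=I_k\oplus I_k',
\end{equation}
where $I'_k$ is a perverse sheaf supported on $U_k\setminus U_k^\circ$.

Baranovsky's correspondence \cite{Bar} in $\widetilde U_k\times\C^2\times\widetilde U_{k-m}$ consists of the triples $(E',z,E)$ such that $E'\subset E$ and $E/E'$ is supported at $z$. It has half the dimension of the product, and it lies in the fiber product over $U_k$. By \cite[\S8.6]{CG}, its class defines $G$-equivariant morphisms of perverse sheaves
\begin{equation}\label{eq:b}
s_{(m)*}(\Q[2]\boxtimes\Pi_{k-m})\xrightarrow{\ b_{-m}\ }\Pi_k\xrightarrow{\ b_m\ }s_{(m)*}(\Q[2]\boxtimes\Pi_{k-m}).
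\end{equation}
Since $H^*_G(\C^2)=R$, these induce $R$-linear operators on $\bigoplus_kH^*_G(\widetilde U_k)$.

Let $\mathbf F=\K[u_1,u_1',u_2,u_2',\dots]$, where $u_i,u_i'$ have charge $i$. For $i>0$ put $\alpha_{-i}=u_i$ and $\alpha_i=i\,\partial/\partial u_i$, and set
$$D=\sum_{i>0}\alpha_{-i}\alpha_i,\qquad \Gamma=\frac12\sum_{i,j>0}(\alpha_{-i}\alpha_{-j}\alpha_{i+j}+\alpha_{-i-j}\alpha_i\alpha_j).$$
Define $\alpha_i',D',\Gamma'$ in the same way from the variables $u'_i$.

\begin{theorem}[Maulik--Okounkov {\cite[\S\S12.2, 14.2]{MO}}]\label{thm:MO}
For a suitable choice of the signs of $\hbar$ and $a$, there is a charge-preserving $\K$-linear isomorphism $\bigoplus_kH^*_G(\widetilde U_k)\otimes_R\K\cong\mathbf F$, sending the unit in charge $0$ to $1$, with the following properties.
\begin{enumerate}
\item The operators $b_{-m}$ and $b_m$ act as $\pm\hbar^{-1}(\alpha_{-m}+\alpha'_{-m})$ and $\pm\hbar(\alpha_m+\alpha_m')$. The signs depend only on $m$ and $k$.
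\item Multiplication by $c_1(\mathscr V)$ acts as $\Theta=\hbar(\Gamma+\Gamma')+a(D-D')$.
\end{enumerate}
\end{theorem}

This is the case of their formulas in which the symplectic form has weight zero. The isomorphism is the stable envelope for the diagonal torus of $\SL$, whose fixed components are products of two Hilbert schemes of $\C^2$. In weight zero the stable envelope is diagonal, so (2) reduces to the formula for the Hilbert scheme \cite{Leh,Vas}.

\section{Duality and Vanishing on the Uhlenbeck Space}

For a sequence $\bm$ of length $q$, set
$$P_\bm=s_{\bm*}(\Q\boxtimes I_{k-|\bm|}),\qquad P_\emptyset=I_k.$$
These complexes are constructible for the strata $\Sigma_\lambda$. Since $s_\bm$ is finite, they are self-dual up to a shift:
\begin{equation}\label{eq:selfdual}
\mathbb DP_\bm\cong P_\bm[4q].
\end{equation}
Note also that $P_{(m)}[2]$ is the intersection complex of the closure of $\Sigma_{(m)}$.

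\subsection{The vanishing theorem}

\begin{lemma}\label{lem:stalks}
Let $i:\Sigma_\lambda\hookrightarrow U_k$ be a stratum, and put $r=k-|\lambda|$.
\begin{enumerate}
\item The complex $i^*P_\bm$ lies in degrees $\le-4r$. The sheaf $\mathscr H^{-4r}i^*P_\bm$ is the direct image of the constant sheaf on $s_\bm^{-1}(\Sigma_\lambda)\cap((\C^2)^q\times U^\circ_{k-|\bm|})$.
\item The complex $i^!P_\bm$ lies in degrees $\ge-4r$. The local system $\mathscr H^{-4r}i^!I_k$ has rank one.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a point with bundle of charge $r$ and partition $\mu$. By Theorem \ref{thm:standard}(3),(4), the stalk of the intersection complex there lies in degrees $\le-4r-4\ell(\mu)$, and it is one-dimensional in the top degree.

The stalk of $P_\bm$ at $y\in\Sigma_\lambda$ is a sum of such stalks, one for each point of $s_\bm^{-1}(y)$. Only the points with $\mu=\emptyset$ contribute in degree $-4r$. This proves (1).

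Each point of $s_\bm^{-1}(y)$ satisfies $q+\ell(\mu)\ge\ell(\lambda)$. Hence $i^*P_\bm[4q]$ lies in degrees $\le-4r-4\ell(\lambda)$. By \eqref{eq:selfdual}, its dual is $i^!P_\bm$. The stratum has real dimension $8r+4\ell(\lambda)$, so this dual lies in degrees $\ge-4r$. For $\bm=\emptyset$, the sheaf in degree $-4r$ is dual to the top cohomology sheaf of $i^*I_k$, which has rank one.
\end{proof}

\begin{proposition}\label{prop:vanishing}
The following hold in the constructible derived category of $U_k$, in its $G$-equivariant version, and on any Borel construction $\mathbb E\times_{\SL}U_k$ with $\mathbb E$ smooth and connected.
\begin{enumerate}
\item $\Hom(P_\bm,P_{\bm'}[e])=0$ for all $\bm,\bm'$ and $e<0$.
\item $\dim\Hom(P_{(m)},I_k)\le1$. A non-zero element has non-zero germ at every point of $\Sigma_{(m)}$.
\item $\dim\Hom(P_{(m,n)},I_k)\le2$.
\end{enumerate}
\end{proposition}

\begin{proof}
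For constructible $P$ and $P'$, the stratification gives a spectral sequence converging to $\Hom(P,P'[e])$, with terms $\Hom(i^*P,i^!P'[e])$ for the various strata. For $P=P_\bm$ and $P'=P_{\bm'}$, Lemma \ref{lem:stalks} shows that these terms vanish if $e<0$. If $e=0$, they equal
$$\Hom(\mathscr H^{-4r}i^*P,\mathscr H^{-4r}i^!P').$$
This proves (1).

Now let $P'=I_k$, so that the target has rank one. The covering in Lemma \ref{lem:stalks}(1) is non-empty only for $\lambda=(m)$ when $\bm=(m)$, and only for $\lambda=(m,n)$ or $(m+n)$ when $\bm=(m,n)$. In each case it is connected, so it contributes at most one dimension. This gives both bounds. In the first case, a non-zero morphism restricts to a non-zero map of rank one local systems on $\Sigma_{(m)}$, and such a map vanishes nowhere.
\end{proof}

\subsection{Vector fields acting on the intersection complex}
Put $\beta_m=\alpha_m+\alpha_m'$ and $\gamma_m=\alpha_m-\alpha'_m$ for $m\ne0$. The $\beta$'s commute with the $\gamma$'s, and
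$$\mathbf F=\mathbf W\oplus\sum_{m>0}\beta_{-m}\mathbf F,\qquad \mathbf W=\K[\gamma_{-1},\gamma_{-2},\dots]=\bigcap_{m>0}\ker\beta_m.$$
On $\mathbf W$ define
\begin{equation}\label{eq:L}
L_m=\frac a\hbar\gamma_m+\frac14\sum_{\substack{i+j=m\\ i,j\ne0}}\gamma_i\gamma_j\qquad(m\ne0),
\end{equation}
and let $L_0$ act in charge $k$ by $k+\wp/\hbar^2$. Since $[\gamma_i,\gamma_j]=2i\delta_{i+j,0}$, these are the standard Virasoro operators of central charge one:
\begin{equation}\label{eq:vir}
[L_m,L_n]=(m-n)L_{m+n}+\frac{m^3-m}{12}\delta_{m+n,0}.
\end{equation}
For $m\neq0$ we have $[D,\alpha_m]=-m\alpha_m$ and $[\Gamma,\alpha_m]=-\frac m2\sum\alpha_i\alpha_j$, with the sum over non-zero $i,j$ such that $i+j=m$. Therefore
\begin{equation}\label{eq:lehn}
[\Theta,\beta_m]=-m\hbar\Big(L_m+\frac14\sum_{\substack{i+j=m\\ i,j\ne0}}\beta_i\beta_j\Big).
\end{equation}

Let $V_k=\mathbb H^*_G(U_k,I_k)$ and $V=\bigoplus_kV_k$. By Theorem \ref{thm:standard}(4), $V_k$ is a free $R$-module with a basis in the degrees $-4\ell(\lambda)$, $|\lambda|=k$.

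\begin{lemma}\label{lem:operators}
We have $V\otimes_R\K=\mathbf W$. For $m>0$, there is an equivariant morphism $\varepsilon_m:P_{(m)}\to I_k$ inducing $L_{-m}:V_{k-m}\to V_k$, and the operator $\hbar^2L_m$ preserves $V$ and has degree $4$.
\end{lemma}

\begin{proof}
There are no non-zero morphisms in either direction between $I_k$ and a perverse sheaf supported on the boundary. By \eqref{eq:b}, it follows that $b_m$ kills $V_k$ and that $b_{-m}$ lands in $\mathbb H^*_G(I'_k)$. The rank of $V_k$ is the number of partitions of $k$, which is the dimension of $\mathbf W$ in charge $k$. So $V\otimes\K=\mathbf W$, and the projection $\mathrm{pr}$ defined by \eqref{eq:decomp} has kernel $\sum_{m>0}\beta_{-m}\mathbf F$.

Now \eqref{eq:lehn} gives
$$\mathrm{pr}\circ\Theta\beta_{-m}|_{\mathbf W}=m\hbar L_{-m},\qquad \mathrm{pr}\circ\beta_m\Theta|_{\mathbf W}=m\hbar L_m.$$
Hence we can take $\varepsilon_m$ to be $\pm1/m$ times the composition
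$$P_{(m)}\to s_{(m)*}(\Q\boxtimes\Pi_{k-m})\xrightarrow{\ b_{-m}\ }\Pi_k[-2]\xrightarrow{\ c_1(\mathscr V)\ }\Pi_k\to I_k.$$
In the same way, $\hbar^2L_m=\pm\frac1m\,\mathrm{pr}\circ b_m\circ c_1(\mathscr V)$ on $V$.
\end{proof}

Addition of points defines a symmetric monoidal product $*$ on complexes on $\bigsqcup_m\mathrm{Sym}^m\C^2$, and an action of these on complexes on $\bigsqcup_kU_k$. Let $\Q_m$ be the constant sheaf on the small diagonal of $\mathrm{Sym}^m\C^2$. Then $P_\bm=\Q_{m_1}*\dots*\Q_{m_q}*I_{k-|\bm|}$.

Restriction to the diagonal gives commutative and associative maps $\mathrm{res}:\Q_m*\Q_n\to\Q_{m+n}$. The maps $(n-m)\,\mathrm{res}$ therefore make $\mathscr L=\bigoplus_{m>0}\Q_m$ a Lie algebra for $*$.

\begin{proposition}\label{prop:module}
The morphisms $\varepsilon_m$ make $I=\bigoplus_kI_k$ a module over $\mathscr L$.
\end{proposition}

\begin{proof}
We must prove that
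$$\varepsilon_m\varepsilon_n-\varepsilon_n\varepsilon_m=(n-m)\,\varepsilon_{m+n}\circ\mathrm{res}\quad\text{in }\Hom(P_{(m,n)},I_k),$$
where the second term includes the exchange of the two points. On $V_{k-m-n}$, the morphisms $\varepsilon_m\varepsilon_n$ and $\varepsilon_{m+n}\circ\mathrm{res}$ induce $L_{-m}L_{-n}$ and $L_{-m-n}$. By \eqref{eq:L}, these operators have degrees exactly $2$ and $1$ in $a$, so they are linearly independent over $\Q$. By Proposition \ref{prop:vanishing}(3), a morphism $P_{(m,n)}\to I_k$ is then determined by its effect on equivariant cohomology. The identity now follows from \eqref{eq:vir}.
\end{proof}

Next we describe the stalks and costalks at $o$. The following is a case of the integral form of the AGT correspondence \cite{BFN}, and we give a short direct proof. Let $S=\Q[x_0,x_1,\dots]$, let $S_k$ be its part of charge $k$, and put
\begin{equation}\label{eq:theta}
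\theta_m=\sum_{n\ge m}(n+m)\,x_{n-m}\frac{\partial}{\partial x_n}\qquad(m\ge1).
\end{equation}
Let $N_k=H^*(i_o^!I_k)$. Applying $\varepsilon_m$ to the class of the origin of $\C^2$ gives an operator $Y_m:N_{k-m}\to N_k$ of degree $4$.

\begin{lemma}\label{lem:lattices}
With this notation:
\begin{enumerate}
\item $V_k/\hbar V_k\cong\Hom_{\Q[x_0]}(S_k,\Q[x_0])$. Here $\wp$ acts as $x_0$, each $x_i$ has degree $4$, and $L_{-m}$ acts as the transpose of $\theta_m$.
\item For $k>0$ we have $N_k=\sum_mY_mN_{k-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following observation. Suppose some homogeneous elements of a finite free graded $R$-module are linearly independent and have the same degrees as a basis. Then they form a basis, by comparison of Hilbert series.

(1) Put $X_m=\hbar^2L_m$ for $m\in\mathbb Z$. These operators preserve $V$. For $|\lambda|=k$, the product $X_\lambda=\prod X_{\lambda_i}$ is a functional $V_k\to V_0=R$ of degree $4\ell(\lambda)$. Its leading term in $a$ is $(a\hbar)^{\ell(\lambda)}\prod\gamma_{\lambda_i}$, so the $X_\lambda$ are linearly independent. By the observation, they are a basis of $\Hom_R(V_k,R)$.

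On $V/\hbar V$ we have $X_0=\wp$, and $X_m=0$ for $m<0$ because $L_m$ preserves $V$ in that case. By \eqref{eq:vir}, the $X_n$ commute on $V/\hbar V$, and
$$[X_n,L_{-m}]=(n+m)X_{n-m}\qquad(m,n>0).$$
On $V_{k-m}$ we have $X_\lambda L_{-m}=[X_\lambda,L_{-m}]$, since $X_\lambda$ vanishes there. So under $X_\lambda\mapsto\prod x_{\lambda_i}$, composition with $L_{-m}$ becomes $\theta_m$.

(2) By duality, the equivariant costalk $H^*_G(i_o^!I_k)$ is free over $R$ with a basis in the degrees $4\ell(\lambda)$. By the localization theorem it embeds in $V_k$. The class of the origin in $H^*_G(\C^2)$ is $-\hbar^2$, so the equivariant version of $Y_m$ is the restriction of $-\hbar^2L_{-m}$. The vectors $\prod Y_{\lambda_i}\cdot1$ have degrees $4\ell(\lambda)$, and their leading terms in $a$ show that they are linearly independent. They therefore form a basis. Tensoring with $\Q$ over $R$ gives a basis of $N_k$.
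\end{proof}

\subsection{A resolution of the open stratum}
By Proposition \ref{prop:module}, we can form the Chevalley--Eilenberg complex of $\mathscr L$ with coefficients in $I$. Its part on $U_k$ is a finite sequence of morphisms
\begin{equation}\label{eq:CE}
\dots\xrightarrow{\ \partial\ }\mathscr C_2\xrightarrow{\ \partial\ }\mathscr C_1\xrightarrow{\ \partial\ }\mathscr C_0=I_k,\qquad \mathscr C_q=\big(\textstyle\bigwedge^q\mathscr L*I\big)|_{U_k},
\end{equation}
with $\partial^2=0$. Each $\mathscr C_q$ is a direct summand of a sum of complexes $P_\bm$.

\begin{theorem}\label{thm:resolution}
There are objects $F_0=\mathscr C_0,F_1,F_2,\dots$ and exact triangles
$$\mathscr C_q[q-1]\to F_{q-1}\to F_q\to\mathscr C_q[q]$$
such that each composition $\mathscr C_{q+1}[q]\to F_q\to\mathscr C_q[q]$ is $\partial$. For any such choice, $F_q\cong\jmath_*\Q[4k]$ when $q\ge k$.
\end{theorem}

\begin{proof}
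\textbf{Step 1}. Suppose $F_q$ has been constructed, with $q\geq1$. The obstruction to lifting $\partial:\mathscr C_{q+1}[q]\to\mathscr C_q[q]$ to $F_q$ lies in $\Hom(\mathscr C_{q+1}[q-1],F_{q-1})$. The object $F_{q-2}$ is an iterated extension of the $\mathscr C_i[i]$ with $i\le q-2$. By Proposition \ref{prop:vanishing}(1), the obstruction group therefore injects into $\Hom(\mathscr C_{q+1},\mathscr C_{q-1})$. The obstruction maps to $\pm\partial^2=0$. So a lift exists, and we let $F_{q+1}$ be its cone.

\medskip\noindent\textbf{Step 2}. Let $y=E+\sum_{i=1}^\ell\lambda_iz_i$ with $\ell\ge1$. We claim that
\begin{equation}\label{eq:surj}
\bigoplus_m\varepsilon_m:\ \bigoplus_mH^*(i_y^!P_{(m)})\to H^*(i_y^!I_k)
\end{equation}
is surjective. We use the product decomposition of Theorem \ref{thm:standard}(3). Near $y$,
$$I_k=\Q[4r]\boxtimes I_{\lambda_1}\boxtimes I_{\lambda_2}\boxtimes\dots\boxtimes I_{\lambda_\ell}.$$
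Recall that $P_{(m)}[2]$ is the intersection complex of $\overline\Sigma_{(m)}$. For $m\le\lambda_1$, the germ of $P_{(m)}$ thus has the direct summand
$$P'=\Q[4r]\boxtimes P_{(m)}\boxtimes I_{\lambda_2}\boxtimes\dots\boxtimes I_{\lambda_\ell},$$
where the second factor is now taken on $U_{\lambda_1}$.

The product space is a cone, so germs of morphisms $P'\to I_k$ at the vertex are the same as global morphisms between these external products. By the K\"unneth formula and Proposition \ref{prop:vanishing}, they form a one-dimensional space, spanned by $\mathrm{id}\boxtimes\varepsilon_m\boxtimes\mathrm{id}$. The germ of the original $\varepsilon_m$ is non-zero on $P'$ by Proposition \ref{prop:vanishing}(2). It is therefore a non-zero multiple of this generator. The claim follows from Lemma \ref{lem:lattices}(2), applied to $U_{\lambda_1}$.

\medskip\noindent\textbf{Step 3}. Fix $E$ and $z_1,\dots,z_\ell$, and consider
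$$N=\bigoplus_{\nu\in\mathbb Z_{\ge0}^\ell}H^*(i^!_{E+\sum\nu_iz_i}I).$$
Applying $\varepsilon_m$ to the class of the point $z_i$ gives an operator $Y_{m,i}$ on $N$. The bracket of $\mathscr L$ is zero on costalks at points, because those of $\mathscr L*\mathscr L$ lie in degree $8$ and those of $\mathscr L$ in degree $4$. Hence the $Y_{m,i}$ commute. Moreover, $H^*(i_y^!\mathscr C_\bullet)$ is the part of multidegree $(\lambda_1,\dots,\lambda_\ell)$ of the Koszul complex of the $Y_{m,i}$ on $N$.

By \eqref{eq:surj}, the $\Q[Y_{m,i}]$-module $N$ is generated by its one-dimensional part of multidegree zero. By Theorem \ref{thm:standard}(3),(4), it has the same dimension as $\Q[Y_{m,i}]$ in every multidegree. So $N$ is free of rank one, and $H^*(i_y^!\mathscr C_\bullet)$ is exact.

For $q\ge k$, it follows that $i_y^!F_q=0$ at every boundary point $y$. Equivalently, $\mathbb DF_q$ vanishes on the boundary. Thus $F_q=\jmath_*\jmath^*F_q=\jmath_*\Q[4k]$.
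\end{proof}

\section{Cohomology of the Model}

We now bound the groups $H^p_{k,n}$. We use the Cousin complex for the order of vanishing of a quadratic differential. The resulting complex has the size of the cochain complex of $z^{n+2}\Q[z]\partial_z$; comparisons of this type go back to Feigin--Fuchs \cite{FF}.

\begin{proposition}\label{prop:cousin}
Let $k\ge1$ and $n\ge0$. The groups $H^p_{k,n}$ are the cohomology of a complex $K^\bullet_{k,n}$, where $\dim K^p_{k,n}$ is the number of partitions of $k$ into $p$ distinct parts, each greater than $n$. In particular,
\begin{equation}\label{eq:range}
H^p_{k,n}\ne0\quad\Longrightarrow\quad p\ge1\ \text{ and }\ k\ge pn+\frac{p(p+1)}2.
\end{equation}
Moreover, $x_0:H^1_{k,n}\to H^1_{k,n+1}$ is injective for $n+1<k$.
\end{proposition}

\begin{proof}
Put $S^0=S$, and define $T^p=S^p[x_p^{-1}]$ and $S^{p+1}=T^p/S^p$ inductively. A basis of $T^p$ is given by the monomials in which $x_0,\dots,x_{p-1}$ have negative exponents, $x_p$ has any exponent, and the other variables have non-negative exponents.

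The derivations $\theta_m$ act on these modules. The differential of $A$ is the sum of $\sum\xi_m\theta_m$ and the differential of $\bigwedge=\bigwedge(\xi_1,\xi_2,\dots)$. So we have an exact sequence of complexes
\begin{equation}\label{eq:cousin}
0\to A\to\textstyle\bigwedge\otimes T^0\to\bigwedge\otimes T^1\to\cdots.
\end{equation}
Consider a monomial of $\bigwedge\otimes T^p$ of charge $k$ and length $n$. Each factor other than $x_p^{\pm1}$ contributes positively to $k-pn$, and the factors $x_0^{-1},\dots,x_{p-1}^{-1}$ together contribute $p(p+1)/2$. Hence, in fixed charge and length, the terms of \eqref{eq:cousin} are finite-dimensional and almost all zero.

Filter $\bigwedge\otimes T^p$ by the exponent of $x_p$ minus the number of factors $\xi_i$. The associated graded differential is
$$\sum_{m\ge1}(p+2m)\,x_p\,\xi_m\frac{\partial}{\partial x_{p+m}}.$$
Since $x_p$ is invertible, this is a de Rham differential in the variables $x_{p+1},x_{p+2},\dots$. Its cohomology lies in degree zero and is spanned by the monomials in $x_0,\dots,x_p$. So $\bigwedge\otimes T^p$ has cohomology only in degree zero. We call this cohomology $K^p$, and by \eqref{eq:cousin} the complex $K^\bullet$ computes $H^*(A)$.

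The dimension of $K^p_{k,n}$ is the number of monomials $x_p^{b}\prod_{i=1}^px_{p-i}^{-a_i}$ with $a_i\ge1$ and $\sum ia_i=k-pn$; the exponent $b$ is determined by $n$. Such a monomial corresponds to the partition of $k$ with the distinct parts $n+a_i+\dots+a_p$, for $1\le i\le p$. This gives the dimension formula and \eqref{eq:range}.

Finally, $K^0_{k,n}=0$, so $H^1_{k,n}\subset K^1_{k,n}$. For $n<k$, the space $K^1_{k,n}$ is spanned by $x_1^kx_0^{n-k}$ plus terms of lower degree in $x_1$. The product of this element with $x_0$ is non-zero in $T^1$ if $n+1<k$.
\end{proof}

We also need the theorem of Goncharova \cite{Gon}, \cite[\S2.3]{Fuk}. It states that for $p\ge1$ the space $H^p(\mathfrak l,\Q)$ is two-dimensional, with generators of charge $p(3p\pm1)/2$. Filter $A$ by the charge of the polynomial factor. The associated graded differential is that of $\bigwedge$, so
\begin{equation}\label{eq:gonch}
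H^p_{k,n}\ne0\quad\Longrightarrow\quad k\ge p(3p-1)/2.
\end{equation}

\section{Hodge Theory of Instanton Moduli Spaces}

Let $\mathbb E$ be the variety of injective linear maps $\C^2\to\C^b$, with $b$ very large compared to $k$. In the bounded range of degrees that concerns us, $\SL$-equivariant cohomology is computed on the varieties $\mathbb E\times_{\SL}(-)$. In particular, put $Z=\mathbb E\times_{\SL}U_k^\circ$. This is a smooth variety, homotopy equivalent to $\mathbb E\times_{\mathrm{SU}(2)}U_k^\circ$. The projection of the latter to $\M_k$ induces
\begin{equation}\label{eq:Z}
H^i(\M_k)\xrightarrow{\ \sim\ }H^i(Z),\qquad i\le8k.
\end{equation}
This gives $H^*(\M_k)$ a mixed Hodge structure.

\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1}. We lift \eqref{eq:CE} to Saito's derived category of mixed Hodge modules \cite{Sai} on $\mathbb E\times_{\SL}U_k$. We use the Tate twist $I_r(2r)$, so that each $P_\bm$ is pure of weight zero. By Theorem \ref{thm:standard}(2) and \eqref{eq:decomp}, the group $\mathbb H^i_{\SL}(P_\bm)$ is then pure of weight $i$.

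For two such objects $P,P'$, the topological groups $\Hom(P,P'[e])$ carry mixed Hodge structures, and there is an exact sequence
$$0\to\mathrm{Ext}^1_{\mathrm{MHS}}(\Q,\Hom(P,P'[e-1]))\to\Hom_{\mathrm{MHM}}(P,P'[e])\to\Hom_{\mathrm{MHS}}(\Q,\Hom(P,P'[e]))\to0.$$
By Proposition \ref{prop:vanishing}(1), the middle term vanishes for $e<0$. For $e=0$ it is the space of Hodge classes in $\Hom(P,P')$.

By Lemma \ref{lem:lattices}(1), $\varepsilon_m$ induces a non-zero map $\mathbb H^i_{\SL}(P_{(m)})\to\mathbb H^i_{\SL}(I_k)$ for some $i\le0$. These two groups have the same weight. So the one-dimensional Hodge structure $\Hom(P_{(m)},I_k)$ has weight zero, and $\varepsilon_m$ lifts. Restrictions to diagonals and permutations of the points also lift. Hence $\partial$ lifts, and the lift has square zero.

Step 1 of the proof of Theorem \ref{thm:resolution} now constructs the $F_q$ as complexes of mixed Hodge modules. Steps 2 and 3, applied on the fibers of the Borel construction, show that $F_k\to\jmath_*\jmath^*F_k=\jmath_*\Q(2k)[4k]$ is an isomorphism.

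\medskip\noindent\textbf{Step 2}. The triangles defining the $F_q$ give a spectral sequence of mixed Hodge structures, compatible with $\wp$:
$$E_1^{-q,i}=\mathbb H^i_{\SL}(\mathscr C_q)\ \Rightarrow\ H^{4k+i-q}(\M_k)(2k).$$
The term $E_1^{-q,i}$ is pure of weight $i$, so the sequence degenerates at $E_2$.

The first page is the charge $k$ part of the chain complex of $\mathfrak l$ with coefficients in $V/\hbar V$, where $e_m$ acts by $L_{-m}$. By Lemma \ref{lem:lattices}(1), and up to the sign of the differential, this is $\Hom_{\Q[x_0]}(A_k,\Q[x_0])$. Here $A_k$ is the charge $k$ part of $A$. It is a bounded complex of finite free $\Q[x_0]$-modules, and its cohomology is finite-dimensional by \eqref{eq:range}. The universal coefficient theorem gives
$$E_2^{-q,*}=\mathrm{Ext}^1_{\Q[x_0]}\big(H^{q+1}(A_k),\Q[x_0]\big)=\Hom_{\Q[x_0]}\big(H^{q+1}(A_k),\Q[x_0^{\pm1}]/\Q[x_0]\big).$$
Taking the coefficient of $x_0^{-1}$ identifies $E_2^{-q,-4n-4}$ with $(H^{q+1}_{k,n})^*$, and there are no other non-zero terms. With $p=q+1$, we obtain
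\begin{equation}\label{eq:gr}
\mathrm{gr}^W_{4j}H^{4j-p+1}(\M_k)\cong(H^p_{k,n})^*,\qquad j=k-n-1.
\end{equation}
These are all the weight graded pieces, and $\wp$ acts on them as the transpose of $x_0$.

\medskip\noindent\textbf{Step 3}. By Morgan's theorem \cite{Mor} (see also \cite{CH}), the algebra of rational polynomial forms on the smooth variety $Z$ is quasi-isomorphic to a commutative differential graded algebra
\begin{equation}\label{eq:morgan}
B=\bigoplus_{w\ge0}B_w,\qquad H^*(B_w)=\mathrm{gr}^W_wH^*(Z).
\end{equation}
The additional grading is multiplicative and preserved by the differential. The resulting isomorphism $H^*(Z)\cong\mathrm{gr}^WH^*(Z)$ is a multiplicative splitting of the weight filtration. It preserves $\wp$, which lies in the lowest weight part of $H^4(Z)$. The theorem follows from \eqref{eq:Z} and \eqref{eq:gr}.
\end{proof}

\subsection{The order of the point class}
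Put
$$\phi(y)=\exp\Big(-\sum_{j\ge1}\frac{y^j}{2j(2j+1)}\Big).$$
The powers of this series are familiar from Chebyshev's equal-weight quadrature formulas.

\begin{lemma}\label{lem:chern}
In $H^*_{\SL}(U_k^\circ)$ we have $c(\mathscr V)=\phi(\wp)^k$.
\end{lemma}

\begin{proof}
Let $\mathscr E$ be the universal bundle on $\mathbb P^2\times U_k^\circ$, and let $h$ be the class of a line. On the line at infinity, $\mathscr E$ is the standard representation of $\SL$. Hence $c_1(\mathscr E)=0$ and $c_2(\mathscr E)=-\wp+kh^2$. Since $\mathscr E$ has rank two,
$$\mathrm{ch}(\mathscr E)=2\cosh\sqrt{\wp-kh^2}=2\cosh\sqrt\wp-kh^2\sum_{j\ge0}\frac{\wp^j}{(2j+1)!}.$$
The direct image of $\mathscr E(-1)$ is $\mathscr V[-1]$, and $\chi(\mathscr O_{\mathbb P^2}(-1))=0$. The Riemann--Roch theorem gives $\mathrm{ch}(\mathscr V)=k\sum\wp^j/(2j+1)!$. Now use $\log c=\sum_{i\ge1}(-1)^{i-1}(i-1)!\,\mathrm{ch}_i$.
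\end{proof}

\begin{lemma}\label{lem:positive}
For $k\ge1$ and $j=\lfloor k/2\rfloor+1$, the coefficient $[y^j]\,\phi(y)^k$ is negative.
\end{lemma}

\begin{proof}
Consider the odd Laurent series $w=v\,\phi(v^{-2})$ and its inverse $v=v(w)$. We have
$$\frac{d\log w}{dv}=\sum_{i\ge0}\frac{v^{-2i-1}}{2i+1}=\operatorname{artanh}(1/v).$$
So $g=w\,dv/dw$ satisfies $v=\coth(1/g)$. Differentiating this relation gives
$$w\frac{dg}{dw}=g^3\sinh^2(1/g)=g+\sum_{r\ge1}\kappa_rg^{1-2r},\qquad\kappa_r>0.$$
Write $g=w(1-f(t))$, where $t=w^{-2}$ and $f=\sum_{i\ge1}f_it^i$. The equation becomes
$$2tf'(t)=\sum_{r\ge1}\kappa_r\,t^r\,(1-f(t))^{-(2r-1)}.$$
By induction, every $f_i$ is positive. Hence
$$v=w+\sum_{i\ge1}\frac{f_i}{2i-1}\,w^{1-2i}$$
has positive coefficients in all odd degrees $\le1$, and $v^2$ has positive coefficients in all even degrees $\le2$.

Put $e=2j-k$, which is $1$ for odd $k$ and $2$ for even $k$. Residues are invariant under a change of variable, so
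$$[y^j]\,\phi^k=[v^{-1}]\,v^{e-1}w^k=\frac1e[w^{-1}]\,w^k\frac{d(v^e)}{dw}=-\frac ke\,[w^{-k}]\,v^e<0.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:pure}
The summands with $p=1$ in Theorem \ref{thm:main} form the subalgebra generated by $\wp$, and this subalgebra is $\Q[\wp]/(\wp^{\lfloor k/2\rfloor+1})$. In particular, $H^1_{k,n}$ is one-dimensional for $n+1\le k\le2n+2$ and zero otherwise.
\end{proposition}

\begin{proof}
By \eqref{eq:gr}, the summand $(H^1_{k,k-1-j})^*$ lies in degree $4j$, and for $j=0$ it is $H^0(\M_k)$. By the last assertion of Proposition \ref{prop:cousin}, multiplication by $\wp$ maps each of these summands onto the next. So $(H^1_{k,k-1-j})^*$ is spanned by $\wp^j$.

If $2j\le k$, then $n=k-1-j$ satisfies $n+1\le k\le2n+2$. In this case $K^1_{k,n}$ is one-dimensional and the other $K^p_{k,n}$ vanish, so $\wp^j\ne0$.

If $j=\lfloor k/2\rfloor+1$, then $c_{2j}(\mathscr V)=0$ because $\mathscr V$ has rank $k$. By Lemmas \ref{lem:chern} and \ref{lem:positive}, this class is a non-zero multiple of $\wp^j$.
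\end{proof}

\subsection{Products and formality}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
\textbf{Step 1}. We identify $H=H^*(\M_k)$ with $\mathrm{gr}^WH$ by means of \eqref{eq:morgan}. On the summand \eqref{eq:gr}, the weight minus the degree is $p-1\geq0$. This quantity is additive under products, so $J_k$ is an ideal.

All weights of $H$ are at most $4k-4$. If $p\ge2$, then $k\ge2n+3$ by \eqref{eq:range}, so the weights of $J_k$ are greater than $2k$. Hence $J_k^2=0$. Proposition \ref{prop:pure} gives the remaining statements about the ring.

\medskip\noindent\textbf{Step 2}. Let $\overline B$ be the quotient of $B$ by the ideal of elements of weight $\ge4k$. Since $Z$ is smooth, $H^i(Z)$ has weights at least $i$. By \eqref{eq:Z} and Step 1, the composition $H\to H^*(Z)\to H^*(\overline B)$ is an isomorphism. So $\overline B$ is a model of $\M_k$. Choose a cocycle of weight $4$ representing $\wp$. This makes $\overline B$ an algebra over $\Q[\wp]$.

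Take a minimal bigraded free resolution $0\to Q_1\to Q_0\to H\to0$ over $\Q[\wp]$. One basis element of $Q_0$ maps to the unit, and we call it $1$. By Step 1 and Proposition \ref{prop:pure}, all other basis elements of $Q_0$ and $Q_1$ have weight greater than $2k$.

Let $Q$ be the cone of $Q_1\to Q_0$. It maps quasi-isomorphically to $H$. It also maps quasi-isomorphically to $\overline B$: send the basis of $Q_0$ to representing cocycles, with $1\mapsto1$, and send the basis of $Q_1$ to primitives of the corresponding relations. We make all choices homogeneous for the weight.

Let $C$ be the free graded-commutative $\Q[\wp]$-algebra on the basis elements of $Q$ other than $1$, with the differential of $Q$. Let $\overline C$ be its quotient by the elements of weight $\ge4k$. Our two maps extend to morphisms of differential graded algebras
$$H\longleftarrow\overline C\longrightarrow\overline B.$$
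A product of two of the free generators has weight greater than $4k$. Hence $\overline C$ is just the part of $Q$ of weight less than $4k$, and both morphisms are quasi-isomorphisms.
\end{proof}

\section{Betti Numbers}

By Proposition \ref{prop:cousin}, we have
\begin{equation}\label{eq:euler}
\sum_p(-1)^p\dim H^p_{k,n}=[w^k]\,\Phi_n(w),\qquad \Phi_n(w)=\prod_{i>n}(1-w^i).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
(1) The vanishing above degree $4k-4$ follows from $p\ge1$ and $n\ge0$. By \eqref{eq:range}, a non-zero summand with $p\ge3$ has degree
$$4(k-n)-p-3\ge4k-\frac{4k}p+p-1\ge\frac{8k}3+2.$$
The summands with $p=1$ are given by Proposition \ref{prop:pure}.

The summand with $p=2$ and $n=k-j-1$ lies in degree $4j-1$. Suppose that $4j-1<8k/3+2$. If $n<0$, then $j=k\le2$, and the stated formula gives zero, as it should. If $n\ge0$, then $k\le3n+5$, so $K^p_{k,n}=0$ for $p\ge3$. Moreover,
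$$\dim K^1_{k,n}=1,\qquad \dim K^2_{k,n}=\max(0,\,j-\lfloor k/2\rfloor).$$
When $K^2_{k,n}\ne0$, the map $K^1_{k,n}\to K^2_{k,n}$ is injective by Proposition \ref{prop:pure}. This gives the formula for $b_{4j-1}$.

(2) For $k\le11$ we have $H^p_{k,n}=0$ for $p\ge3$ by \eqref{eq:gonch}. So $H^2_{k,n}$ is determined by \eqref{eq:euler} and Proposition \ref{prop:pure}. Modulo $w^{12}$,
\begin{align*}
\Phi_0&=1-w-w^2+w^5+w^7,\\
\Phi_1&=1-w^2-w^3-w^4+w^7+w^8+w^9+w^{10}+w^{11},\\
\Phi_2&=1-w^3-w^4-w^5-w^6+w^9+w^{10}+2w^{11},\\
\Phi_3&=1-w^4-w^5-w^6-w^7-w^8+w^{11},
\end{align*}
and $\Phi_n=1-w^{n+1}-\dots-w^{2n+2}$ for $n\ge4$. The negative terms account for $H^1_{k,n}$. The positive terms in charge $k\geq1$ give $\dim H^2_{k,n}$, which contributes in degree $4(k-n)-5$.

(3) Suppose the total Betti number is $O(k^M)$. By \eqref{eq:euler}, for each $n$ we then have
$$|\Phi_n(w)|=O\big((1-|w|)^{-M-1}\big)\qquad(|w|<1).$$
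For a positive integer $N$, take $w=\exp(2\pi\sqrt{-1}\,\tau)$ with $\tau=\sqrt{-1}/(N\sqrt{-1}+1)$. Then $\mathrm{Im}\,\tau=1/(N^2+1)$, so the bound is $O(N^{2M+2})$.

The function $|\eta(\tau)|(\mathrm{Im}\,\tau)^{1/4}$ is invariant under $\SL(\mathbb Z)$, where $\eta$ is Dedekind's function. Hence $|\Phi_0(w)|\ge|\eta(\tau)|\ge|\eta(\sqrt{-1})|$. Since $|\tau|\le1/N$, we also have $|1-w^i|\le2\pi i/N$. It follows that $|\Phi_n(w)|\ge c_nN^n$ for some $c_n>0$. For $n>2M+2$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AJ}]
By Theorem \ref{thm:ring}, the kernel of \eqref{eq:AJ} starts in degree $4\lfloor k/2\rfloor+4$, and the cokernel is $J_k$. For $k\ge12$ we have $4\lfloor k/2\rfloor+7<8k/3+2$. By Theorem \ref{thm:betti}(1), the lowest non-zero degree of $J_k$ is then $4\lfloor k/2\rfloor+7$. By Theorem \ref{thm:betti}(2), the same holds for $k=5$ and $7\le k\le11$, while $J_k=0$ for $k=1,2,3,4,6$.
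\end{proof}

\begin{remark}
Theorem \ref{thm:main} and \eqref{eq:euler} give
$$\sum_{k\ge1}\chi(\M_k)\,w^k=\sum_{n\ge0}\big(1-\Phi_n(w)\big).$$
By an identity of Uchimura \cite{Uch}, the right side equals $\sum_{i\ge1}w^i/(1-w^i)$. This recovers Furuta's formula \eqref{eq:furuta}, which was not used above.
\end{remark}

\end{document}
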